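# Hyperpencils and generic projective maps on symplectic manifolds of every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Gompf's conjecture that every sufficiently large multiple of an integral symplectic form on a closed manifold comes from a hyperpencil. This characterizes closed symplectic manifolds topologically in all dimensions. For every $m$ we also construct approximately holomorphic maps to $\mathbb{CP}^m$ whose germs are topologically equivalent to generic holomorphic germs, a goal stated by Auroux in 2000. In particular, every closed symplectic $2n$-manifold is a branched cover of $\mathbb{CP}^n$. The maps are real slices of complex Lagrangian submanifolds in a complexification.

## 1. Introduction

Let $(X^{2n},\omega)$ be a closed symplectic manifold with $[\omega]$ integral, and let $L$ be a Hermitian line bundle with a connection of curvature $-2\pi i\omega$. Let $\omega_0$ be the Fubini–Study form on $\mathbb{CP}^m$, with area $1$ on a line. Donaldson's program [D1] uses approximately holomorphic sections of $\mathbb C^{m+1}\otimes L^k$ to produce maps to $\mathbb{CP}^m$ that behave like algebraic linear systems.

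### Previous results

Maps with holomorphic local models were constructed for $m=1$ by Donaldson [D2] and for $m=2$ by Auroux [A1, A2]. They were also known for $m\ge 2n$, where they are immersions [MPS, A3].

For arbitrary $m$, Auroux [A3] made the *holomorphic part* of the jet generic. This does not control the map near its critical points, where $\bar\partial f$ may dominate $\partial f$ in some directions. He identified as the natural goal the construction of maps that are everywhere locally topologically conjugate to generic holomorphic maps. See also [A2, §1] and [G2, §1].

Gompf studied the converse problem. He calls an almost complex structure $J$ *$(\omega_0,f)$-compatible* if $f^*\omega_0$ is $J$-invariant and $f^*\omega_0(v,Jv)>0$ for $v\notin\ker df$. A critical point $x$ is *wrapped* if the limits at $x$ of vectors in $\ker df$ at regular points span a subspace of real codimension at most $2$ in $\ker df_x$.

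**Definition** [G1, Definition 2.4]. A *hyperpencil* on a closed oriented $2n$-manifold $X$, $n\geq2$, is a finite set $B$ and a smooth map $f:X\setminus B\to\mathbb{CP}^{n-1}$ such that:

1. near each point of $B$, $f$ is the projectivization $\mathbb C^n\setminus 0\to\mathbb{CP}^{n-1}$ in an oriented chart;
2. each critical point is wrapped and has a neighborhood with a continuous $(\omega_0,f)$-compatible almost complex structure;
3. each fibre $F_y=f^{-1}(y)\cup B$ contains finitely many critical points, and each component of their complement in $F_y$ meets $B$.

Gompf proved [G1, Theorem 2.11] that a hyperpencil determines an isotopy class $\Omega(f)$ of symplectic forms. It is the class of any symplectic form that represents $f^*[\omega_0]\in H^2(X\setminus B)=H^2(X)$ and tames a continuous almost complex structure on $X$ which is $(\omega_0,f)$-compatible off $B$.

He conjectured that every large multiple of an integral symplectic form arises in this way [G1, Conjecture 1.2]. The theorems of Donaldson and Auroux give this in dimensions $4$ and $6$. To my knowledge the conjecture has remained open in every dimension $\geq 8$, as has Auroux's problem for $3\le m<2n$.

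### New results

**Theorem A (Gompf's conjecture).** *Let $\omega$ be an integral symplectic form on a closed $2n$-manifold $X$, $n\ge2$. For every sufficiently large integer $k$ there is a hyperpencil $f$ on $X$ with $k\omega\in\Omega(f)$. Consequently, a closed oriented manifold of dimension $2n\geq 4$ admits a symplectic form inducing its orientation if and only if it admits a hyperpencil.*

Let $J^r(n,m)$ be the space of $r$-jets at $0$ of holomorphic maps $\mathbb C^n\to\mathbb C^m$. Call a subset *invariant* if it is preserved by $GL_n(\mathbb C)$ acting on the source and by translations of the target. Below, $o(1)$ means uniformly small as $k\to\infty$, with the metric of $X$ multiplied by $k$.

**Theorem B.** *Fix $m\ge1$ and a finite Whitney stratification $\mathcal S$ of some $J^r(n,m)$ by invariant algebraic submanifolds, for instance a refinement of the Thom–Boardman partition. There is an $\omega$-compatible $J$ such that, for all large $k$, there exist a closed symplectic submanifold $B\subset X$ of codimension $2m+2$ (empty if $m\geq n$) and a smooth map $f:X\setminus B\to\mathbb{CP}^m$ with the following properties.*

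**(a)** *$f^*[\omega_0]=k[\omega]$ on $X\setminus B$. Near $B$, $f$ is the projectivization of a section of $\mathbb C^{m+1}\otimes L^k$ vanishing transversally along $B$.*

**(b)** *There are a smooth almost complex structure $J_k=J+o(1)$ on $X$ and an $\omega_0$-compatible complex structure $I_k=i+o(1)$ on the bundle $f^*T\mathbb{CP}^m$ such that $df\circ J_k=I_k\circ df$.*

**(c)** *There is an open set $X^\circ\subset X\setminus B$, equal to $X$ if $m\ge n$, such that $f$ is a submersion outside a compact subset of $X^\circ$. For each $x\in X^\circ$ there are real-analytic coordinates $z\in\mathbb C^n$ centered at $x$, and affine coordinates $y$ centered at $f(x)$, in which $y=f(z)$ is the solution of*
$$y=\Phi(z,\bar y),\qquad \Phi(z,w)\ \text{holomorphic}.\tag{1}$$
*At the origin, $dz$ is complex linear and unitary up to $o(1)$, and $\partial_w\Phi=o(1)$.*

**(d)** *The germ of $f$ at such a point $x$ is equivalent, by homeomorphisms of source and target, to the holomorphic germ $h=\Phi(\cdot,0)$. The germ $h$ has finite singularity type, and $j^rh$ is transverse to $\mathcal S$. If $(n,m)$ lies in Mather's nice range, then $h$ is stable and the equivalence can be taken real-analytic.*

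**Corollary C.** *For all large $k$ there is a smooth branched covering $f:X\to\mathbb{CP}^n$ of degree $k^n\int_X\omega^n$, each of whose germs is topologically equivalent to a finite holomorphic germ. For every $t>0$, the form $(f^*\omega_0+t\omega)/(k+t)$ is symplectic and isotopic to $\omega$.*

We do not address uniqueness of these maps, or smooth equivalence in (d) outside the nice range.

### Method

The earlier constructions remove $\bar\partial f$ by hand, one singularity type at a time. We treat all types at once. We replace the sections by holomorphic ones on a complexification $X_{\mathbb C}$. These define an almost Lagrangian complex submanifold of $X_{\mathbb C}\times(\mathbb{CP}^m)_{\mathbb C}$, which a holomorphic Moser flow makes exactly Lagrangian. Its part over the real locus $\mathbb{CP}^m$ defines $f$. Because the submanifold is complex we get (1), and because it is Lagrangian we get the exact compatibility in (b).

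Describing complex structures by complex Lagrangians is an idea from Semmes [S] and Donaldson [D3]. The use of rescaled limits follows Mohsen [Mo]. Section 7 follows the Thom–Mather method [GWPL].

## 2. Rescaled limits and generic sections

### 2.1. Analytic data

By the theorems of Whitney and Grauert–Morrey, we may regard $X$ as a real-analytic submanifold of $\mathbb R^N$ and approximate smooth data by analytic data. Realize $L$ as an analytic subbundle of a trivial Hermitian bundle, and approximate its connection by an analytic unitary connection $\nabla$. The new curvature is $-2\pi i\omega'$, where $\omega'$ is isotopic to $\omega$ by Moser's theorem. So we may assume $\omega'=\omega$.

Polar decomposition with respect to an analytic metric gives an analytic compatible $J$. Put $g=\pi\omega(\cdot,J\cdot)$ and $g_k=kg$.

The objects $L,\nabla,\omega,J$ extend holomorphically to a small complexification $X_{\mathbb C}$ of $X$, and we keep their names. Let $V\subset TX_{\mathbb C}$ be the $(-i)$-eigenbundle of the extended tensor $J$. The identity $\omega(J\cdot,J\cdot)=\omega$ persists on $X_{\mathbb C}$, so $V$ is $\omega$-isotropic.

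### 2.2. Blow-ups

Choose $x\in X$ and unitary frames of $(T_xX,g_k)$ and $L_x$. They identify $T_xX\otimes\mathbb C$ with $\mathbb C^n_z\times\mathbb C^n_\zeta$, so that $T_xX=\{\zeta=\bar z\}$ and $V_x=\{z=0\}$. The complexified exponential map gives a holomorphic chart of radius comparable to $\sqrt k$. Trivialize $L^k$ on it by radial parallel transport.

By Taylor's formula, as $k\to\infty$,
$$2\pi k\omega\to i\sum dz_a\wedge d\zeta_a,\qquad V\to\{dz=0\},\qquad \nabla\to d+\tfrac12(z\cdot d\zeta-\zeta\cdot dz).\tag{2}$$
The convergence is uniform on compact subsets of $\mathbb C^{2n}$, and uniform in $x$ and the frames.

Sections $s'_k$ of $\mathbb C^{m+1}\otimes L^k$ over $X$ are *asymptotically holomorphic* if $|\nabla^as_k'|=O(1)$ and $|\nabla^a\bar\partial s'_k|=O(k^{-1/2})$ for every $a\ge 0$. Take any sequence $k_j\to\infty$, with points $x_j$ and frames. By Arzelà–Ascoli and (2), along a subsequence we have
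$$s'_{k_j}\to e^{-|z|^2/2}\sigma(z)\quad\text{in }C^\infty_{\rm loc}(\mathbb C^n),$$
where $\sigma:\mathbb C^n\to\mathbb C^{m+1}$ is entire and $|\sigma|\le Ce^{|z|^2/2}$. We call such a subsequence a *blow-up* with *limit* $\sigma$.

We will repeatedly use the following principle. *To prove a statement for all large $k$ and all $x$, it suffices to prove it for large $j$ along every blow-up.* Indeed, a sequence of counterexamples would contain a blow-up.

### 2.3. Finite singularity type

Let $(\mathcal O,\mathfrak m)$ be the ring of holomorphic germs at $0\in\mathbb C^n$. For $h:(\mathbb C^n,0)\to(\mathbb C^m,0)$, put
$$T(h)=\sum_a\mathcal O\,\partial_ah+(h_1,\dots,h_m)\mathcal O^m.$$
The germ has *finite singularity type* if $\dim\mathcal O^m/T(h)<\infty$. Equivalently, $dh$ is onto at all points of $h^{-1}(0)\setminus0$ near $0$.

Let $Z_\ell\subset J^\ell(n,m)$ be the invariant closed algebraic set defined by
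$$\dim\mathcal O^m/\big(T(h-h(0))+\mathfrak m^\ell\mathcal O^m\big)\ge\ell .$$
For $h(0)=0$, Nakayama's lemma gives
$$j^\ell h(0)\notin Z_\ell\ \Longrightarrow\ \mathfrak m^\ell\mathcal O^m\subset T(h).\tag{3}$$

Tougeron's theorem says that $\operatorname{codim}Z_\ell\to\infty$. We recall the argument. By (3), $Z_{\ell'}$ lies over $Z_\ell$ when $\ell'>\ell$. Let $q$ be a polynomial map of degree $\le\ell$ with $q(0)=0$. By Sard's theorem, adding a generic homogeneous map of degree $\ell+1$ makes $q$ transverse to zero off the origin. So every jet has an extension outside $Z_{\ell'}$ for large $\ell'$. Applying this to one point of each component of $Z_\ell$ shows that the codimension eventually increases.

Fix $\ell$ with $\operatorname{codim}Z_\ell>n$, and write $Z=Z_\ell$.

### 2.4. Generic sections

We use Auroux's transversality theorem [A3, Theorem 1.1 and Proposition 3.1] in the following form. Suppose $J^r(n,m+1)$ has a finite Whitney stratification by complex submanifolds invariant under $GL_n(\mathbb C)\times\mathbb C^*$. Then there are asymptotically holomorphic sections $s'_k$ whose holomorphic $r$-jets are transverse to the induced strata, uniformly in $k\gg 0$.

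**Lemma 1.** *Let $\mathcal C$ be a finite collection of invariant, smooth, locally closed algebraic subvarieties of $J^r(n,m)$. One can choose $s'_k$ so that every limit $\sigma$ satisfies:*

1. *if $\sigma(0)=0$, then $d\sigma(0)$ is onto;*
2. *if $\sigma_b(0)\ne0$ and $\varphi=(\sigma_a/\sigma_b)_{a\ne b}$, then $j^r\varphi$ is transverse at $0$ to every member of $\mathcal C$.*

*Proof.* Let $G$ be the group acting on $J^r(n,m+1)$ generated by $GL_n(\mathbb C)$ and by multiplication by jets of nonvanishing functions. For each $b$, the map $j^r\sigma\mapsto j^r\varphi$ is a submersion on $\{\sigma_b(0)\neq0\}$. The preimages of members of $\mathcal C$, and the set $\{\sigma(0)=0\}$, are constructible and $G$-invariant.

The usual construction of an algebraic Whitney stratification compatible with these sets successively removes singular and Whitney-irregular loci. It therefore gives $G$-invariant strata. Apply Auroux's theorem to them.

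Along a blow-up, the holomorphic jets of $s'_k$ converge in $C^1$ to the map
$$a\mapsto j^r_{u=0}\big(e^{-\bar a\cdot u-|a|^2/2}\sigma(a+u)\big).$$
By uniformity, this map is transverse to the strata at $a=0$. It differs from $a\mapsto j^r\sigma(a)$ by the action of an element of $G$ depending smoothly on $a$. So $j^r\sigma$ is also transverse to the strata at $0$, and both claims follow. ∎

We apply the lemma with $\mathcal C$ containing the following sets, pulled back to a common jet order:

- the strata of an invariant stratification of $Z$;
- the loci where the linear part has a given rank;
- the strata of $\mathcal S$;
- finitely many varieties depending only on $(n,m)$, specified in §7 and used only for (d).

Since $\operatorname{codim}Z>n$, every $\varphi$ as in the lemma has $j^\ell\varphi(0)\notin Z$.

## 3. Holomorphic sections on the complexification

**Lemma 2.** *After shrinking $X_{\mathbb C}$, there are holomorphic sections $s_k$ of $\mathbb C^{m+1}\otimes L^k$ over $X_{\mathbb C}$ such that, along every blow-up with limit $\sigma$,*
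$$s_{k_j}\to e^{-z\cdot\zeta/2}\sigma(z)\quad\text{locally uniformly on }\mathbb C^{2n}.$$

*Proof.* We use an analytic substitute for the Bergman kernel. For nearby $p,p'\in X$, let $E_1(p,p'):L_{p'}\to L_p$ be parallel transport along the short geodesic, multiplied by $e^{-d_g(p,p')^2/2}$. For arbitrary $p,p'$, let $E_0(p,p'):L_{p'}\to L_p$ be orthogonal projection in the ambient trivial bundle.

Near the diagonal, $E_1=e^\psi E_0$ with $\psi$ analytic and zero on the diagonal. Let $\psi_2(\cdot,p')$ be the second-order Taylor polynomial of $\psi(\cdot,p')$ at $p'$, in the coordinate given by orthogonal projection of $p-p'\in\mathbb R^N$ to $T_{p'}X$. Then $\psi_2$ is analytic on all of $X\times X$. For a large constant $K$, the analytic kernel
$$E=E_0\exp(\psi_2-K|p-p'|^4)$$
agrees with $E_1$ to second order along the diagonal and has $|E|<1$ off the diagonal. By compactness it extends holomorphically in $p$ to a fixed complexification. Define
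$$s_k(p)=\pi^{-n}\int_XE(p,p')^k\,s'_k(p')\,d\mathrm{vol}_{g_k}(p').$$

In the chart centered at $x$, write $p=(z,\zeta)$ and $p'=(z',\bar z')$. The second-order expansion of $E_1$ at $(x,x)$ gives
$$k\log E(p,p')=z\cdot\bar z'-\tfrac12z\cdot\zeta-\tfrac12|z'|^2+O\big(k^{-1/2}(|p|+|z'|)^3\big).$$
This holds for complex $p$ as well as real $p$, because the Taylor coefficients are the same.

Fix a small $\delta>0$, and let $|p|\le R$. For $|z'|\le\delta\sqrt k$, the expansion gives $|E|^k\le C_Re^{-|z'|^2/4}$. On the rest of $X$ we have $|E|\le1-c$ for some $c>0$ and all large $k$, so that region contributes $O(k^n(1-c)^k)$.

By dominated convergence, $s_{k_j}$ converges uniformly on $|p|\le R$ to
$$e^{-z\cdot\zeta/2}\,\pi^{-n}\int_{\mathbb C^n}e^{z\cdot\bar z'-|z'|^2}\sigma(z')\,d\mathrm{vol}(z')=e^{-z\cdot\zeta/2}\sigma(z).$$
The last equality follows by substituting $z'=z+v$ and using the mean value property. ∎

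From now on we write $s=s_k$. By Cauchy's estimates, its derivatives converge too.

## 4. The complex Lagrangian

Put $Y=\mathbb{CP}^m$. Its complexification is
$$Y_{\mathbb C}=\{(y,w)\in\mathbb P(\mathbb C^{m+1})\times\mathbb P((\mathbb C^{m+1})^*):w(y)\ne0\},$$
in which $Y=\{w=\bar y\}$. We use $y,w$ also for local lifts to vectors and covectors, and write $dw(v)=\sum v_a\,dw_a$. The holomorphic extension of $\omega_0$ is given by
$$-2\pi i\,\omega_0=d\big(dw(y)/w(y)\big).$$
It is nondegenerate along $Y$. It is invariant under the transitive action of $GL_{m+1}(\mathbb C)$, so it is nondegenerate everywhere.

On the open set $\{w(s)\neq0\}\subset X_{\mathbb C}\times Y_{\mathbb C}$, define the holomorphic $1$-form
$$\alpha=\frac{w(\nabla s)}{w(s)}+dw\Big(\frac{s}{w(s)}-\frac{y}{w(y)}\Big).$$
It does not depend on the lifts, because the vector in parentheses lies in $\ker w$. In a frame of $L^k$ with connection form $\theta$, we have $\alpha=d\log w(s)+\theta-dw(y)/w(y)$. Hence
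$$d\alpha=-2\pi i\,(k\omega-\omega_0).\tag{4}$$

Let $\nabla''s=\nabla s\circ\frac12(1+iJ)$ be the component of $\nabla s$ along $V$. Put
$$\beta=w(\nabla''s)/w(s),\qquad\alpha'=\alpha-\beta.$$
The form $\alpha'$ annihilates $V$ and the $y$-directions. It is therefore a section of a holomorphic subbundle of rank $n+m$ of the cotangent bundle. Let $W_0$ be the set of its transverse zeros as a section of this subbundle. Then $W_0$ is a complex submanifold of dimension $n+m$. Since $\alpha'$ vanishes along it, $d\alpha'$ restricts to zero on $W_0$.

Set $\Theta_t=d\alpha'+t\,d\beta$. On the open set where $\Theta_t$ is nondegenerate for all $t\in[0,1]$, define holomorphic vector fields $v_t$ by $\Theta_t(v_t,\cdot)=-\beta$. Let $\Psi$ be their time-one flow, on the open set where it exists. Moser's computation gives $\Psi^*d\alpha=d\alpha'$. Define
$$W=\Psi(W_0\cap\operatorname{dom}\Psi).$$

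**Proposition 3.** *$W$ is a complex Lagrangian submanifold for $k\omega-\omega_0$. Along a blow-up with limit $\sigma$, on compact subsets of $\mathcal D=\{w(\sigma(z))\ne0\}\subset\mathbb C^{2n}\times Y_{\mathbb C}$, it converges smoothly and with multiplicity one to*
$$W_\infty=\{\,y=[\sigma(z)],\ \ \zeta=\partial_z\log w(\sigma(z))\,\}.\tag{5}$$

*Proof.* The first claim follows from (4) and the construction.

By (2) and Lemma 2, locally uniformly on $\mathcal D$ we have $\beta\to0$ and
$$\alpha'\to\alpha'_\infty=\big(\partial_z\log w(\sigma)-\zeta\big)\cdot dz+dw\Big(\frac{\sigma}{w(\sigma)}-\frac y{w(y)}\Big).$$
The zero set of $\alpha'_\infty$ is (5). Along it, the derivative of $\alpha'_\infty$ in the variables $(\zeta,y)$ is invertible.

The forms $\Theta_t=d\alpha-(1-t)d\beta$ converge to a nondegenerate form, so $v_t\to0$. Thus on each compact subset of $\mathcal D$, the maps $\Psi^{\pm1}$ are eventually defined and converge to the identity. There $W$ is the zero set of $\alpha'\circ\Psi^{-1}$, which converges to $\alpha'_\infty$. The implicit function theorem finishes the proof. ∎

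## 5. Proof of Theorem B (a)–(c)

By Lemma 1(1), there is $\varepsilon>0$ such that, for large $k$,
$$x\in X,\ |s(x)|\le4\varepsilon\ \Longrightarrow\ \nabla s|_{T_xX}\text{ has a right inverse of norm}\le1/\varepsilon.\tag{6}$$
Otherwise, counterexamples with $\varepsilon\to0$ and $k\to\infty$ would give a limit with $\sigma(0)=0$ and $d\sigma(0)$ not onto. If $m\ge n$, then (6) says that $|s|>4\varepsilon$ on $X$.

Put $B=X\cap s^{-1}(0)$ and $X^\circ=\{x\in X:|s(x)|>3\varepsilon\}$. Since $\nabla''s=o(1)$ on $X$, (6) shows that $B$ is a symplectic submanifold.

### Step 1. The real slice

The bundle $V|_X$ is a real complement to $TX$ in $TX_{\mathbb C}|_X$. So the formula $\rho(\exp_xv)=x$, for small $v\in V_x$, defines a real-analytic retraction $\rho$ of a neighborhood of $X$ onto $X$. In the chart centered at $x$ we have $\rho^{-1}(x)=\{z=0\}$. Along a blow-up, $\rho$ converges smoothly to $(z,\zeta)\mapsto(z,\bar z)$.

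For $x\in X$ with $|s(x)|>\varepsilon$, let $\zeta_x=\langle\nabla_zs,s\rangle/|s|^2$, evaluated at the center of this chart. Define
$$N_x=\{z=0,\ |\zeta-\zeta_x|<1\}\times\{y\in Y:\angle(y,[s(x)])<\pi/4\}.$$
This is an open subset of $\rho^{-1}(x)\times Y$, independent of the frames.

In the limit along a blow-up, the closure of $N_x$ is a compact subset of $\mathcal D$. By (5), it meets $W_\infty$ only at its center. The intersection is transverse. Indeed, the real dimensions are complementary, and a common tangent vector has $\delta z=0$, hence $\delta y=0$, hence $\delta w=\overline{\delta y}=0$, hence $\delta\zeta=0$.

So for large $k$, $W$ meets $N_x$ transversally in exactly one point $\iota(x)$. By the implicit function theorem:

- $\iota$ is real-analytic;
- near $\iota(x)$, its image is all of $W\cap(X_{\mathbb C}\times Y)$;
- along blow-ups centered in $\{|s|\geq 2\varepsilon\}$, it converges smoothly near $0$ to $z\mapsto(z,\partial_z\log|\sigma|^2,[\sigma(z)])$.

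Let $\hat f$ be the $Y$-component of $\iota$. On $\{|s|\ge2\varepsilon\}$, the $C^1$-distance from $\hat f$ to $[s]$ is $o(1)$.

### Step 2. Complex structures

Suppose $|s(x)|\geq 2\varepsilon$. At $\iota(x)$, consider the complex subspace
$$D=TW\cap(V\oplus TY_{\mathbb C}),$$
and let $\Lambda\subset T_{\hat f(x)}Y\otimes\mathbb C$ be its projection.

In the limit, $(z,w)$ are coordinates on $W_\infty$, the intersection defining $D$ is transverse, and $D=\{dz=0\}$. This subspace projects isomorphically onto $\{dy=0\}=T^{0,1}Y$, and it is a real complement to $d\iota(T_xX)$ in $TW_\infty$.

For large $k$, therefore, $D$ and $\Lambda$ are smooth bundles of rank $m$, and the natural maps
$$T_xX\longrightarrow TW/D,\qquad T_{\hat f(x)}Y\longrightarrow TY_{\mathbb C}/\Lambda$$
are real isomorphisms. Their targets are complex vector spaces, so they define complex structures $\hat J=J+o(1)$ on $TX$ and $\hat I=i+o(1)$ on $\hat f^*TY$.

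Under these isomorphisms, $d\hat f$ is the complex linear map $TW/D\to TY_{\mathbb C}/\Lambda$ induced by projection. Thus
$$d\hat f\circ\hat J=\hat I\circ d\hat f .$$

The form $k\omega-\omega_0$ vanishes on $D$ because $W$ is Lagrangian, and $\omega$ vanishes on $V$. Hence $\omega_0$ vanishes on $\Lambda$. But $\Lambda$ is the $(-i)$-eigenspace of $\hat I$, so $\omega_0$ is $\hat I$-invariant. Since $\hat I$ is close to $i$, it is $\omega_0$-compatible.

### Step 3. Extension toward the base locus

Set $f=\hat f$ on $\{|s|\ge3\varepsilon\}$ and $f=[s]$ on $\{0<|s|\le2\varepsilon\}$. In between, interpolate along short geodesics of $Y$ using a fixed cutoff function of $|s|$. Then $f$ is homotopic to $[s]$, and $[s]^*\mathcal O(1)\cong L^k$. This proves (a).

Compatible complex structures are parametrized by a convex domain of symmetric tensors, the Siegel disc. Using parallel transport along the same geodesics and convex interpolation, choose a compatible $I_k=i+o(1)$ on $f^*TY$. We take it equal to $\hat I$ where $|s|\ge3\varepsilon$, and to $i$ where $|s|\le2\varepsilon$.

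Up to a unitary identification, $|s|\,d[s]$ is $\nabla s$ followed by orthogonal projection to $s^\perp$. By (6) and Step 1, on $\{0<|s|\le4\varepsilon\}$ the map $|s|\,df$ is bounded, has a uniformly bounded right inverse, and has antilinear part $o(1)$. In particular $f$ is a submersion there.

To construct $J_k$, describe a complex structure near $J$ by its $(-i)$-eigenspace, the graph of a small map $\mu:T^{0,1}X\to T^{1,0}X$. Let $A$ be a real linear map from $T_xX$ to a Hermitian vector space. Let $A'$ and $A''$ be the restrictions of its complex linear extension to $T^{1,0}$ and $T^{0,1}$. Then $A$ is complex linear for $\mu$ exactly when
$$A''+A'\mu=0.$$
This condition is affine in $\mu$. If $A'$ is onto, it has the solution $\mu=-A'^*(A'A'^*)^{-1}A''$.

We now have local smooth solutions $\mu=o(1)$ of the equation $df\circ J_k=I_k\circ df$, on open sets covering $X$:

- on $X^\circ$, use $\hat J$;
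- on $\{0<|s|<4\varepsilon\}$, use the formula with $A=|s|\,df$ and the structure $I_k$;
- on a small neighborhood of a point of $B$, use the formula with $A=ds$ in the radial trivialization. This makes $s$ holomorphic, and hence also $f=[s]$.

A partition of unity combines them into the required $J_k$. This proves (b).

### Step 4. The local equation

Consider a blow-up centered at points $x_j\in X^\circ$. Choose a standard affine chart containing $[\sigma(0)]$, and the conjugate chart for $w$. Translate both so that $y=w=0$ at $\iota(x_j)$. Let $\varphi$ be $[\sigma]$ in the limiting coordinates, so that $\varphi(0)=0$.

By Proposition 3, near $\iota(x_j)$ the manifold $W$ is a holomorphic graph over a fixed polydisc in $(z,w)$. Its $y$-component satisfies
$$\Phi_j(z,w)\to\varphi(z),\qquad\Phi_j(0,0)=0.\tag{7}$$
The functions $z\circ\iota$ converge smoothly to the standard coordinates, so they form a chart on $X$. The real slice is $\{w=\bar y\}$. In this chart $f$ is therefore given by $y=\Phi_j(z,\bar y)$. This proves (c). ∎

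We record two consequences, valid at every $x\in X^\circ$ for large $k$. Put $h=\Phi(\cdot,0)$ and $R(z)=\partial_z\Phi(z,\overline{f(z)})$. Differentiating (1) shows that $df_z$ is $R(z)$ followed by a real linear isomorphism.

**(F1)** *Near $x$, the fibre of $f$ through $x$ is the complex analytic set $h^{-1}(0)$, and $df$ is onto at all of its points other than possibly $x$.*

Indeed, $R=dh$ on this fibre. Since $Z$ is closed, (7) gives $j^\ell h(0)\notin Z$. So $h$ has finite singularity type.

**(F2)** *The map $(z,a,b)\mapsto bR(z)a^{-1}$, with $a\in GL_n(\mathbb C)$ and $b\in GL_m(\mathbb C)$, is a submersion to $\operatorname{Hom}(\mathbb C^n,\mathbb C^m)$ at $(0,1,1)$.*

Indeed, $R\to d\varphi$ in $C^1$. For $d\varphi$, the assertion is transversality to the rank strata, which holds by Lemma 1. Being a submersion is an open condition.

## 6. Proof of Theorem A

Take $m=n-1$. Then $B$ is finite. For large $k$, the structure $J_k$ is tamed by $\omega$. By (b), it is $(\omega_0,f)$-compatible on $X\setminus B$. We check the three conditions in the definition.

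**Condition 1.** In a local frame of $L^k$, the section $s$ is a chart near each point of $B$. It preserves orientation because its derivative is $J_k$-linear. In this chart $f$ is projectivization.

**Condition 2.** It remains to show that a critical point $x$ is wrapped. Let $0\ne v\in\ker df_x=\ker R(0)$. Choose surjective maps $R_\nu:\mathbb C^n\to\mathbb C^{n-1}$ with $R_\nu v=0$ and $R_\nu\to R(0)$. By (F2),
$$R_\nu=b_\nu R(z_\nu)a_\nu^{-1}\qquad\text{with }(z_\nu,a_\nu,b_\nu)\to(0,1,1).$$
So $z_\nu$ is a regular point, $a_\nu^{-1}v\in\ker df_{z_\nu}$, and $a_\nu^{-1}v\to v$. Thus every vector of $\ker df_x$ is a limit of the required kind.

**Condition 3.** The critical set is a compact subset of $X^\circ$. By (F1), it meets each fibre in a finite set.

Suppose a component $C$ of $F_y\setminus\operatorname{Crit}f$ misses $B$. Near each point of $B$ the fibre is a disc without critical points, so $\overline C$ also misses $B$. Near each critical point the fibre is a complex analytic curve by (F1), and its branches are parametrized by discs.

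Hence there are a closed surface $\tilde C$ and a smooth map $u:\tilde C\to f^{-1}(y)$ that takes the complement of a finite set diffeomorphically onto $C$. The surface $C$ is $J_k$-holomorphic. With the resulting orientation, $\int u^*\omega>0$. On the other hand, (a) gives
$$k\int u^*\omega=\int(f\circ u)^*\omega_0=0,$$
a contradiction.

So $f$ is a hyperpencil. The form $k\omega$ represents $f^*[\omega_0]$ and tames $J_k$, so $k\omega\in\Omega(f)$.

Finally, any symplectic form can be perturbed to one with rational class and then scaled to be integral. Together with Gompf's theorem, this gives the last assertion of Theorem A. ∎

## 7. Local models

It remains to prove (d). We compare $f$ with $h$ through the germs $f_t$ defined by
$$y=\Phi(z,t\bar y),\qquad 0\le t\le1.\tag{8}$$

### 7.1. A universal family

Let $P=J^{2\ell}(n,m)$, viewed as the space of polynomial maps of degree $\le2\ell$. Define
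$$U=\{(a,q)\in\mathbb C^n\times P:\ q(a)=0,\ j^\ell q(a)\notin Z\},\qquad \Pi(a,q)=q.$$
The variety $U$ is smooth. The map $\Pi$ fails to be a submersion exactly on the set $\Sigma$ where $dq(a)$ is not onto. By (3), the fibres of $\Pi|_\Sigma$ are discrete algebraic sets, hence finite. The affine group of $\mathbb C^n$ acts compatibly on $U$ and $P$.

**Lemma 4.** *$P$ has a finite algebraic Whitney stratification, preserved by the affine group of $\mathbb C^n$, with the following properties. As $S'$ runs over its strata, the sets $\Pi^{-1}(S')\cap\Sigma$ and $\Pi^{-1}(S')\setminus\Sigma$ form a Whitney stratification of $U$. Each map $\Pi^{-1}(S')\cap\Sigma\to S'$ is a local biholomorphism, and $\Pi$ is a Thom map.*

*Proof.* Use descending induction on $d$. Suppose we have stratified the complement of a closed subvariety $P_d$ of dimension $\le d$ that is preserved by the group. Then $\Sigma_d=\Sigma\cap\Pi^{-1}(P_d)$ also has dimension $\le d$.

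Call a point of $P_d$ bad if $P_d$ is not a $d$-manifold there, or if Whitney's conditions fail there for an earlier stratum. Call a point of $\Sigma_d$ bad in any of these cases:

- $\Sigma_d$ is not a $d$-manifold there;
- $\Pi|_{\Sigma_d}$ is not an immersion there;
- Whitney's conditions fail there for an earlier stratum of $U$, or for the part of $U\setminus\Sigma$ over the smooth $d$-dimensional locus of $P_d$.

By generic smoothness and Whitney's theorem, the bad points lie in subvarieties of dimension $<d$. Let $P_{d-1}$ be the Zariski closure of the bad points of $P_d$ together with the images of the bad points of $\Sigma_d$. It is preserved by the group. Take $P_d\setminus P_{d-1}$ as the next stratum.

Off $\Sigma$, the Whitney and Thom conditions hold because $\Pi$ is a submersion. Along a stratum contained in $\Sigma$, Thom's condition is vacuous because $\Pi$ is an immersion on that stratum. ∎

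For each stratum $S'$, put $S=\{q\in S':(0,q)\in\Sigma\}$. Translation in the source identifies $\Pi^{-1}(S')\cap\Sigma$ with $\mathbb C^n\times S$. So $S$, if nonempty, is smooth of dimension $\dim S'-n$.

We include the invariant varieties $\mathbb C^m+S\subset P$ in the collection $\mathcal C$ of §2.4. Here $\mathbb C^m$ denotes the constant maps.

### 7.2. Three standard facts

*Contact equivalence* means changing the source coordinates and multiplying by an invertible matrix of functions. For deformations, both may depend on the parameters. An equivalence of deformations thus identifies their zero sets over the parameter space.

**(i) Determinacy** [Ma, MN]. Suppose $h(0)=0$ and $j^\ell h(0)\notin Z$, and let $q=j^{2\ell}h(0)$. Then $q=M\cdot(h\circ\chi)$, where $M-1$ and $\chi-\mathrm{id}$ have entries in $\mathfrak m^{\ell+1}$.

This is Mather's homotopy argument. By (3), $q-h\in\mathfrak m^{\ell+1}T(h')$ for every $h'$ on the segment from $h$ to $q$.

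**(ii) Versality** [MN]. Suppose the parameter derivatives of a deformation of $q$ span $\mathcal O^m/T(q)$. Then every holomorphic deformation of $q$ is contact equivalent to a pullback of it by a holomorphic germ $\gamma$.

Moreover, $d\gamma(0)$ may be any linear map that matches the parameter derivatives modulo $T(q)$. This holds because the given deformation is pulled back from the miniversal one by a submersion.

**(iii) Thom's second isotopy lemma, in local form** [GWPL, Chapter II]. Let $u\in\Sigma$. Let $\gamma_t:(\mathbb R^{2m},0)\to(P,\Pi(u))$, $t\in[0,1]$, be a smooth family of germs transverse at $0$ to the stratum through $\Pi(u)$. Then the pulled-back maps $\gamma_t^*U\to\mathbb R^{2m}$ have topologically equivalent germs at $(0,u)$.

Indeed, the total pullback is a Thom map whose strata submerse onto the $t$-axis. One integrates controlled lifts of $\partial_t$, with the lift on the target chosen tangent to $\{0\}\times[0,1]$. This is possible because that segment lies in a single stratum.

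### 7.3. Proof of Theorem B (d)

Work along a blow-up as in (7), and put $h_j=\Phi_j(\cdot,0)$. We know that $h_j$ has finite singularity type. Its jet is transverse to $\mathcal S$ for large $j$, by Lemma 1 and openness of transversality to a Whitney stratification.

If $d\varphi(0)$ is onto, then $f$ and $h_j$ are both real-analytic submersions and we are done. Otherwise let $q=j^{2\ell}\varphi(0)$, and let $S'$ be its stratum. Then $q\in S$.

Transversality to $\mathbb C^m+S$ says that
$$P=\mathbb C^m+T_qS+\operatorname{span}_{1\le a\le n}\{j^{2\ell}(\partial_a\varphi)(0)\}.$$
In particular $\dim P\le m+\dim S+n$, so $\operatorname{codim}S'\le m$.

Let $H\subset P$ be the space of homogeneous maps of degree $2\ell$. We have $j^{2\ell}(\partial_a\varphi)(0)\in\partial_aq+H$. Also $\partial_aq\in T_qS'$, since $S'$ is preserved by source translations. Therefore
$$P=\mathbb C^m+T_qS'+H.$$
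Since $\dim P/T_qS'\le m$, there is a linear map $\lambda:\mathbb C^m\to H$ such that
$$y\mapsto-y+\lambda(y)\quad\text{maps onto }P/T_qS'.\tag{9}$$
To find $\lambda$, map the kernel of $\mathbb C^m\to P/T_qS'$ into $H$ so as to cover the cokernel, and set $\lambda=0$ on a complement of that kernel.

Let $q_j=j^{2\ell}h_j(0)$, so that $q_j\to q$. With $M_j,\chi_j$ from (i), consider the deformation of $q_j$ given by
$$M_j(z)\big(\Phi_j(\chi_j(z),w)-y\big),$$
with parameters $(y,w)$. Modulo $\mathfrak m^\ell\mathcal O^m$, its parameter derivative is $(y,w)\mapsto-y+\partial_w\Phi_j(\cdot,0)w$.

By (3), $T(q_j)$ contains $\mathfrak m^\ell\mathcal O^m$, and hence contains $H$. So (ii) applies to the family parametrized by $P$. It gives a germ $\gamma_j:(\mathbb C^{2m},0)\to(P,q_j)$ that induces our deformation and satisfies
$$d\gamma_j(0)(y,w)=-y+\lambda(y)+j^\ell\big(\partial_w\Phi_j(\cdot,0)w\big)(0).$$
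In particular, $\{y=\Phi_j(z,w)\}$ is isomorphic to $\gamma_j^*U$ as a germ over $(y,w)$-space. Restricting to $w=t\bar y$, we see that the germ $f_t$ of (8) is the pullback of $\Pi$ at $(0,q_j)$ by
$$\gamma_{j,t}(y)=\gamma_j(y,t\bar y).$$

By (7), $d\gamma_{j,t}(0)$ converges to the map (9), uniformly in $t$. By Whitney's condition (a), for large $j$ every $\gamma_{j,t}$ is transverse at $0$ to the stratum through $q_j$.

If $(0,q_j)\in\Sigma$, then (iii) shows that $f=f_1$ is topologically equivalent to $h_j=f_0$. If not, both are submersions.

Finally, suppose $(n,m)$ is in the nice range. Then, outside a contact-invariant algebraic set of codimension $>n$, the jet space of sufficiently high order is a finite union of contact orbits [Ma, MN]. Include in $\mathcal C$ these orbits and invariant strata of the exceptional set, allowing an arbitrary constant term.

By Mather's criterion, transversality to its contact orbit means that $\varphi$ is stable. Equivalently, the constants span $\mathcal O^m/T(\varphi)$. By (3) this is an open condition on the $\ell$-jet, so it holds for $h_j$.

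Apply (ii) to the deformation $h_j-y'$, $y'\in\mathbb C^m$. It induces $\Phi_j-y$ by a germ $y'=\gamma_j(y,w)$. By (7), we may choose $d\gamma_j(0)$ to converge to $(y,w)\mapsto y$. Then $f$ is the pullback of $h_j$ by the real-analytic local diffeomorphism $y\mapsto\gamma_j(y,\bar y)$. ∎

### 7.4. Proof of Corollary C

Take $m=n$, so that $B=\emptyset$ and $X^\circ=X$. A germ $(\mathbb C^n,0)\to(\mathbb C^n,0)$ of finite singularity type is finite, since a positive-dimensional fibre would consist of critical points. By (d), $f$ is therefore open and finite-to-one, with the stated local models.

By (F2), its critical set is a finite union of submanifolds of real codimension at least $2$. Elsewhere $f$ is a local diffeomorphism, and it preserves orientation by (b). The degree is given by (a).

By (b), the closed form $(f^*\omega_0+t\omega)/(k+t)$ tames $J_k$ for every $t>0$. It is cohomologous to $\omega$, which also tames $J_k$. Moser's theorem applied to the segment between the two forms gives the isotopy. ∎
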